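# The size of asymptotic syzygies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein and Lazarsfeld proved that almost all Koszul groups $K_{p,q}$, $1\le q\le n$, of a very positive embedding of an $n$-fold in $\mathbf P^r$ are nonzero. We determine their dimensions to first order: $\dim K_{p,q}/\big(r\binom rp\big)$ converges to an explicit function of $n$, $q$ and $t=\lim p/r$. A single weight $q$ dominates, and it changes exactly at the zeros of an Eulerian polynomial. We also prove the Ein–Erman–Lazarsfeld normal distribution conjecture for the middle row in every odd dimension, and show that it is false in general.

## 1. Introduction

Let $X$ be a projective variety of dimension $n\ge1$ over an algebraically closed field $\Bbbk$ of any characteristic. Let $A,P,B$ be Cartier divisors with $A$ ample. For $d\gg0$ put
$$L_d=dA+P,\qquad r=r_d=h^0(L_d)-1,\qquad k_{p,q}=\dim K_{p,q}(X,B;L_d).$$
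The symbol $O(\cdot)$ denotes an upper bound.

### Previous results

Let $X$ be smooth and $1\le q\le n$. Ein and Lazarsfeld [EL] proved that $k_{p,q}\neq0$ for $C_1d^{q-1}\le p\le r_d-C_2d^{n-1}$. If $H^i(B)=0$ for $0<i<n$, the range extends to $r_d-C_2d^{n-q}$. Effective versions are due to Zhou [Z] and Ein–Erman–Lazarsfeld [EEL2].

The strongest general result is Park's [P1, P2], whose vanishing part builds on a reduction by Raicu. The set of $p$ with $k_{p,q}\ne0$ is an interval $[c_q(d),\,r_d-c'_q(d)]$ with $c_q(d)=\Theta(d^{q-1})$. Moreover $c_q'(d)=\Theta(d^{n-q})$, unless $q\geq2$ and $H^{q-1}(B)\ne0$, in which case $c'_q(d)=q-1$.

So the orders of magnitude in the nonvanishing range are settled. What remains is the size of the groups, which is Problem 7.3 of [EL]. The main prediction, for $B=0$, is the following.

**Conjecture [EEL1].** *For each $1\le q\le n$ there is a function $F_q(d)$ such that $F_q(d)\,k_{p_d,q}\to e^{-a^2/2}$ whenever $p_d=r_d/2+a\sqrt{r_d}/2+o(\sqrt{r_d})$.*

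This is proved for curves in [EEL1], and Erman [Er] showed that Betti tables of curves are asymptotically pure. There are related results for random flag complexes [EY] and for certain semi-ample sequences on Hirzebruch surfaces [Br]. For $n\ge2$ and $A$ ample, I know of no variety for which the conjecture was decided, or for which the leading term of the Betti numbers at $p\sim tr_d$ was known. This account of the literature is from memory.

### New results

Define the Eulerian numbers $\alpha_{n,i}$ and a polynomial $E_n$ by
$$\sum_{j\ge0}j^nT^j=\frac{\sum_{i=1}^n\alpha_{n,i}T^i}{(1-T)^{n+1}},\qquad E_n(t)=\sum_{i=1}^n(-1)^{i-1}\alpha_{n,i}\,t^{i-1}(1-t)^{n-i}.$$
Thus $E_1=1$, $E_2=1-2t$ and $E_3=1-6t+6t^2$. It is classical, and reproved in §5, that $E_n$ has $n-1$ zeros $\tau_1<\dots<\tau_{n-1}$ in $(0,1)$. Put $\tau_0=0$, $\tau_n=1$, and
$$\beta_{n,q}(t)=\begin{cases}t^{1-q}(1-t)^q\,|E_n(t)|&\text{if }1\le q\le n\text{ and }\tau_{q-1}<t<\tau_q,\\0&\text{otherwise.}\end{cases}$$

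**Theorem 1.** *Let $X$ be any projective variety, possibly singular. If $d\to\infty$ and $p/r_d\to t\in(0,1)$, then for every $q$*
$$\boxed{\ \frac{k_{p,q}}{r_d\binom{r_d}{p}}\longrightarrow\beta_{n,q}(t).\ }$$
*In particular, if $\tau_{q-1}<t<\tau_q$, the proportion of $p$-th syzygies that have weight $q$ tends to $1$.*

The limit does not depend on $X$, $A$, $P$, $B$ or the characteristic. On every surface the dominant weight changes from $1$ to $2$ at $t=1/2$. On every threefold it changes at $t=(3\pm\sqrt3)/6$.

The non-dominant groups are still large. The next statement is a short supplement to the construction in [EL], and it makes their theorem quantitative over its whole range.

**Theorem 2.** *Let $X$ be smooth and $1\le q\le n$. There are integers $a_d=O(d^{q-1})$ and $b_d=r_d-O(d^{n-1})$ such that, for $d\gg0$,*
$$k_{p,q}\ge\binom{b_d-a_d}{p-a_d}\qquad(a_d\le p\le b_d).$$
*If $H^i(B)=0$ for $0<i<n$, this also holds for a second pair $a_d=O(d^{n-1})$, $b_d=r_d-O(d^{n-q})$.*

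**Theorem 3.** (a) *The Conjecture holds when $n$ is odd and $q=(n+1)/2$. For every $X$ and $B$, with $p_d$ as in the Conjecture,*
$$k_{p_d,q}\sim |E_n(\tfrac12)|\;2^{r_d}\sqrt{\frac{r_d}{2\pi}}\;e^{-a^2/2}.$$
*The share of this row in the sum of all Betti numbers tends to $1$.*

(b) *The Conjecture is false for $X=\mathbf P^2\times\mathbf P^2$, $L_d=\mathcal O(2d,d)$ and $q=1$.*

I do not determine the exact order of the non-dominant groups. For smooth $X$, $1\le q\le n$ and $p\sim tr$, Theorems 1 and 2 place them between $e^{-O(d^{n-1})}\binom rp$ and $o\big(r\binom rp\big)$.

### Method and credits

We treat all twists of a Veronese embedding together, as one module over the polynomial ring, following Bruns–Conca–Römer [BCR]. As in [EL], we induct by hyperplane sections. The main point is that the connecting maps have asymptotically maximal rank.

To prove this we carry a second statement through the induction: the relative size of any submodule is asymptotically nondecreasing in the degree. This is a linear analogue of the normalized matching property of posets, and Step 5 of §4 is modelled on the product theorem of Harper and Hsieh–Kleitman. The appearance of Eulerian numbers in Veronese Hilbert series is well known [BW], but it controls only alternating sums of Betti numbers.

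## 2. Three standard lemmas

For a graded $\operatorname{Sym}V$-module $R$ with finite-dimensional pieces, $K_{p,q}(R;V)$ is the homology at $\Lambda^pV\otimes R_q$ of the Koszul differential $\delta$. Contractions by elements of $V^*$ anticommute with $\delta$, and
$$\delta(v\wedge\omega)+v\wedge\delta\omega=v\cdot\omega\qquad(v\in V).\tag{1}$$

**Lemma 4.** *Let $V=W\oplus W'$. Let $R^\circ$ be $R$ with the action of $W'$ replaced by zero. Then*
$$\dim K_{p,q}(R;V)\le\dim K_{p,q}(R^\circ;V)=\sum_j\binom{\dim W'}{p-j}\dim K_{j,q}(R;W).$$

*Proof.* Scaling the action of $W'$ by $\epsilon\ne0$ gives an isomorphic complex. Specialize to $\epsilon=0$ and use semicontinuity. ∎

**Lemma 5.** *Let $G$ be a graded vector space with a finite homogeneous basis $(g_\gamma)$. Let $Y\subset\Lambda V\otimes G$ be a graded subspace stable under contractions by $V^*$. There are families $\Delta_\gamma$ of subsets of $\{1,\dots,\dim V\}$, each closed under taking subsets, such that*
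$$\dim Y_p=\sum_\gamma\#\{I\in\Delta_\gamma:|I|=p-\deg g_\gamma\}\quad\text{for all }p.$$

*Proof.* Order the basis elements $e_I\otimes g_\gamma$ first by $\gamma$ and then by $\sum_{i\in I}2^i$. Let $\Delta_\gamma$ consist of those $I$ for which $e_I\otimes g_\gamma$ is the leading term of some $y\in Y$. If $i\in I$, the contraction $\iota_i y$ has leading term $\pm e_{I\setminus i}\otimes g_\gamma$. ∎

**Lemma 6** (Green [G, 3.a.1]). *Let $\mathcal L,\mathcal M$ be line bundles on a projective variety. Let $W\to H^0(\mathcal L)$ be a linear map with kernel of dimension $c$, and let $G\subset H^0(\mathcal M)$ be a subspace. Then $\delta:\Lambda^jW\otimes G\to\Lambda^{j-1}W\otimes H^0(\mathcal L\otimes\mathcal M)$ is injective for $j\ge\dim G+c$.*

*Proof.* Splitting off the kernel reduces to $c=0$. Take the basis $e_i$ of $W$ dual to evaluation at general points $y_i$. If $\sum e_I\otimes s_I$ is a cycle, evaluation at $y_i$ gives $s_I(y_i)=0$ for all $i\in I$. Since $|I|\ge\dim G$, we get $s_I=0$. ∎

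## 3. The limiting profiles

Fix $t\in(0,1)$ and put $\lambda=t/(1-t)$. We define numbers $z_m$ and functions $f_m$, starting from $z_0=0$ and $f_0=\mathbf 1_{[0,1)}$.

Given $z=z_{m-1}$ and $f=f_{m-1}$, let $z_m=u\in(z,z+1)$ be the unique solution of
$$\int_z^uf=\lambda\int_u^{z+1}f.\tag{2}$$
In other words, $u$ is the $t$-quantile of $f$. Put
$$f_m(s)=\int_{-\infty}^sf\,\mathbf 1_{(u,\infty)}-\frac1\lambda\int_{-\infty}^{s-1}f\,\mathbf 1_{(-\infty,u)}
=\begin{cases}\int_u^sf,&u\le s\le z+1,\\ \lambda^{-1}\int_{s-1}^uf,&z+1\le s\le u+1,\\0,&\text{otherwise.}\end{cases}\tag{3}$$

**Lemma 7.** *For $m\ge1$, the function $f_m$ is Lipschitz, is positive exactly on $(z_m,z_m+1)$, and is log-concave there. Moreover $f_m\le(1-t)^m$, $0<z_m<m$, and $z_m$ is continuous in $t$.*

*Proof.* Use induction on $m$. Indefinite integrals of a log-concave function are log-concave (Prékopa), so both pieces in (3) are log-concave. The first increases, the second decreases, and they agree at $z+1$ by (2). Hence $f_m$ is log-concave. Its maximum is $\int_u^{z+1}f=(1-t)\int f\le(1-t)^m$.

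Suppose $f$ varies continuously with $t$ in $L^1$. Then its unique $t$-quantile $u$ is continuous in $t$, and by (3) so is $f_m\in L^1$. The other assertions are immediate. ∎

## 4. The polynomial ring

Let $S=\Bbbk[x_0,\dots,x_n]$. A sequence of data $(d,V,\phi,p)$ is *admissible* if $d\to\infty$, the map $\phi:V\to S_d$ is a linear surjection, and $p/r\to t$, where $r=\dim V-1$. Replacing $p$ by $p\pm1$ preserves admissibility, and $\binom r{p-1}/\binom rp\to\lambda$.

For $0\le m\le n$ let $S^{(m)}=S/(x_{m+1},\dots,x_n)$. Let $H^{(m)}_{p,j}$ be the homology of
$$\Lambda^{p+1}V\otimes S^{(m)}_{j-d}\to\Lambda^pV\otimes S^{(m)}_j\to\Lambda^{p-1}V\otimes S^{(m)}_{j+d}.$$
Then $H^{(m)}_p=\bigoplus_jH^{(m)}_{p,j}$ is a finitely generated graded $S$-module, and it is killed by $S_d$ because of (1). For a graded submodule $Q\subset H^{(m)}_p$ put
$$\rho_Q(j)=\dim Q_j/\dim H^{(m)}_{p,j}.$$

**Theorem 8.** *For $0\le m\le n$, the following hold along every admissible sequence.*

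(a) $\dim H^{(m)}_{p,j}=\binom rp d^m\big(f_m(j/d)+o(1)\big)$, *uniformly in $j\in\mathbf Z$.*

(b) *Let $J\subset(z_m,z_m+1)$ be a compact interval. Then $\rho_Q(j)\le\rho_Q(j')+o(1)$, uniformly over all graded submodules $Q\subset H_p^{(m)}$ and all $j\le j'$ with $j/d,\,j'/d\in J$.*

*Proof.* We have $H_p^{(0)}\cong\Lambda^p\Bbbk^r\otimes\Bbbk[x_0]/(x_0^d)$, so both claims hold for $m=0$.

Let $m\ge1$ and assume both claims for $m-1$. Write
$$M_p=H^{(m)}_p,\qquad N_p=H_p^{(m-1)},\qquad x=x_m,\qquad \nu=\tbinom rp d^m,$$
and let $f,z,u$ be as in §3. Reduction modulo $x$ gives the long exact sequence
$$\cdots\to M_{p,j-1}\xrightarrow{x}M_{p,j}\to N_{p,j}\xrightarrow{\partial}M_{p-1,j+d-1}\xrightarrow{x}M_{p-1,j+d}\to\cdots.\tag{4}$$
Let $I_p=\ker\partial\subset N_p$, so that $I_p\cong M_p/xM_p$. Since $x^dM_p=0$, induction shows that $M_p$ lives in degrees $0\le j<(m+1)d$. All sums over degrees below therefore have $O(d)$ nonzero terms.

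**Step 1: two filtrations.** For $1\le\ell\le d$ define submodules of $N_p$ by
$$\mathcal Z_p^\ell=\partial^{-1}(x^\ell M_{p-1}),\qquad \mathcal B^\ell_p=\text{image of }\{\mu\in M_p:x^\ell\mu=0\}.$$
We claim that
$$S_{d-\ell}\cdot\mathcal Z_p^\ell\subset\mathcal B_p^\ell.\tag{5}$$

Lift a class of $\mathcal Z^\ell_p$ to $\omega\in\Lambda^pV\otimes S^{(m)}$. Then $\delta\omega=x(x^\ell\eta+\delta\gamma)$ for some $\eta,\gamma$. After replacing $\omega$ by $\omega-x\gamma$, we have $\delta\omega=x^{\ell+1}\eta$.

Given $g\in S_{d-\ell}$, choose $v\in V$ with $\phi(v)=x^\ell g$. By (1),
$$\delta(v\wedge\omega)=x^\ell\zeta,\qquad\text{where }\zeta=g\omega-x\,(v\wedge\eta).$$
Since $x$ is a nonzerodivisor on $S^{(m)}$, the element $\zeta$ is a cycle. Its class is killed by $x^\ell$, and it reduces to $g\omega$ modulo $x$. This proves (5).

Next we compare $\mathcal B_p^\ell$ with $\mathcal B_{p-1}^\ell$. Write $V=V'\oplus V''$, where $V'=\ker(V\to S_d^{(m-1)})$. Then $c=\dim V''=O(d^{n-1})=o(r)$. For each fixed degree $a$,
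$$\bigoplus_pN_{p,a}=\Lambda V'\otimes G,$$
where $G$ is the Koszul homology with respect to $V''$ and lies in homological degrees $0,\dots,c$.

The subspace $\bigoplus_p\mathcal B^\ell_{p,a}$ is stable under contractions, so Lemma 5 applies to it. If a subset-closed family on $\dim V'$ elements has $\varphi_i$ members of size $i$, double counting gives $(\dim V'-i+1)\varphi_{i-1}\ge i\varphi_i$. Using this for $p-c\le i\le p$ gives
$$\dim\mathcal B^\ell_{p-1,a}\ \ge\ \frac{p-c}{r+2-p}\dim\mathcal B^\ell_{p,a}\ =\ (\lambda+o(1))\dim\mathcal B^\ell_{p,a}.\tag{6}$$

**Step 2: a difference inequality.** Decompose $M_{p-1}$ into graded cyclic $\Bbbk[x]$-modules, which we call strings. Each string occupies an interval of degrees. Let $F(j,a)$ be the number of strings contained in $[a,\,j+d-1]$.

Suppose $\ell=j+d-a$ lies in $[1,d]$. By (4),
$$F(j,a)-F(j-1,a)=\dim(N_p/\mathcal Z_p^\ell)_j,\qquad F(j,a)-F(j,a+1)=\dim\mathcal B^\ell_{p-1,a}.$$
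Indeed, both sides of the first equation count the strings of length at most $\ell$ that end in degree $j+d-1$. Both sides of the second count the strings of length at most $\ell$ that start in degree $a$.

Now let $j\le a$, with $j/d$ and $a/d$ in a fixed compact subinterval of $(z,z+1)$. Apply hypothesis (b) to the submodule generated by $\mathcal Z^\ell_{p,j}$. By (5), its degree $a$ part lies in $\mathcal B^\ell_{p,a}$. Hence
$$\frac{\dim\mathcal Z^\ell_{p,j}}{\dim N_{p,j}}\le\frac{\dim\mathcal B^\ell_{p,a}}{\dim N_{p,a}}+o(1)\le\frac{\dim\mathcal B^\ell_{p-1,a}}{\dim N_{p-1,a}}+o(1).$$
The second inequality uses (6) and $\dim N_{p-1,a}/\dim N_{p,a}\to\lambda$. So, uniformly for such $j$ and $a$,
$$\mathcal DF(j,a):=\frac{F(j,a)-F(j-1,a)}{\dim N_{p,j}}+\frac{F(j,a)-F(j,a+1)}{\dim N_{p-1,a}}\ \ge\ 1-o(1).\tag{7}$$

**Step 3: a minimum principle.** Put
$$\Phi(s)=\int_z^sf,\qquad\Psi(s)=\lambda\int_s^{z+1}f,\qquad\kappa=\Phi(u)=\Psi(u),\qquad j_0=\lfloor ud\rfloor.$$
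Fix $\epsilon>0$ with $z+\epsilon<u<z+1-\epsilon$. The smooth function
$$g(y_1,y_2)=\tfrac12\Big(y_1+y_2-\sqrt{(y_1-y_2)^2+\epsilon^2}\Big)$$
satisfies $\partial_1g+\partial_2g=1$ and $g\le\min(y_1,y_2)$. Define
$$F_\epsilon(j,a)=(1-\epsilon)\,\nu\, g\big(\Phi(j/d),\Psi(a/d)\big)$$
on the rectangle of integer points
$$j_1:=\lfloor(z+\epsilon)d\rfloor\le j\le j_0\le a\le a_1:=\lceil(z+1-\epsilon)d\rceil .$$

Hypothesis (a) gives
$$\dim N_{p,j}=\frac\nu d\big(f(j/d)+o(1)\big),\qquad \dim N_{p-1,a}=\frac\nu d\big(\lambda f(a/d)+o(1)\big).$$
Since $f$ is continuous and bounded below on the relevant interval, $\mathcal DF_\epsilon=1-\epsilon+o(1)$ uniformly. By (7), for large $d$ we have $\mathcal D(F-F_\epsilon)>0$ at every point with $j>j_1$ and $a<a_1$.

Such a point cannot minimize $F-F_\epsilon$ on the rectangle, because at a minimum both differences are $\le0$. So the minimum is attained where $j=j_1$ or $a=a_1$. There $F\ge0$ and $F_\epsilon\le(1+\lambda)\epsilon\nu$, because $f\le1$. Therefore
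$$F(j_0,j_0)\ge\nu\big((1-\epsilon)(\kappa-\epsilon/2)-(1+\lambda)\epsilon-o(1)\big).$$
Since $\epsilon$ is arbitrary, $F(j_0,j_0)\ge(\kappa-o(1))\nu$.

On the other hand, counting strings by their last or their first degree gives
$$F(j_0,j_0)\le\sum_{j\le j_0}\dim(N_p/I_p)_j\le\sum_{j\le j_0}\dim N_{p,j}=(\kappa+o(1))\nu,$$
$$F(j_0,j_0)\le\sum_{a\ge j_0}\dim I_{p-1,a}\le\sum_{a\ge j_0}\dim N_{p-1,a}=(\kappa+o(1))\nu.$$
All these inequalities are therefore equalities up to $o(\nu)$. This holds for every admissible sequence, so we may shift $p$. We obtain
$$\sum_{j\le j_0}\dim I_{p,j}+\sum_{j\ge j_0}\dim(N_p/I_p)_j=o(\nu),\tag{8}$$
and likewise with $p+1$ in place of $p$.

**Step 4: proof of (a).** By (4),
$$\dim M_{p,j}=\sum_{v\le j}\dim I_{p,v}-\sum_{v\le j-d}\dim(N_{p+1}/I_{p+1})_v.$$
By (8) and hypothesis (a), these two sums divided by $\nu$ approximate the two integrals in (3) at $s=j/d$, uniformly in $j$. This proves (a).

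**Step 5: proof of (b).** Write $h=f_m$, and let $Q\subset M_p$ be a graded submodule. Let $j\le j'$, and put $s=j/d$ and $s'=j'/d$. All errors below are uniform in $Q,j,j'$. We treat three ranges.

*(i) Both $s$ and $s'$ lie in a fixed compact subinterval of $(u,z+1)$.*

Let $Q^{(i)}\subset I_p$ be the image of $(Q:x^i)=\{\mu\in M_p:x^i\mu\in Q\}$. These submodules of $N_p$ increase with $i$. Writing $\ker x$ for the kernel of $x$ on $M_p$, we have exact sequences
$$0\to(\ker x)_{v-1}\to(Q:x^{i+1})_{v-1}\xrightarrow{x}(Q:x^i)_v\to Q^{(i)}_v\to0.$$
Summing over $i+v=j$ gives
$$\dim Q_j=\sum_{v\le j}\dim Q_v^{(j-v)}-\sum_{v<j}\dim(\ker x)_v.$$
The second sum is at most $\sum_{v\le j-d}\dim N_{p+1,v}$, which is $o(\nu)$ since $j-d<zd$. The terms $v\le j_0$ of the first sum total $o(\nu)$ by (8). Hence
$$\rho_Q(j)=\mathbb E\big[\rho_{Q^{(j-v)}}(v)\big]+o(1),\qquad v=\lceil dy\rceil,$$
where $y$ is a random point of $(u,s)$ with density proportional to $f$. The distribution function of $y$ is $h(y)/h(s)$.

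Define $y'$ and $v'$ in the same way for $s'$, and couple them by
$$h(y')/h(s')=h(y)/h(s).$$
As $h$ is strictly increasing here, $y\le y'$. Log-concavity gives $h(y+s'-s)/h(y)\ge h(s')/h(s)$, so $y'\le y+s'-s$. Therefore
$$v\le v'\le v+j'-j.\tag{9}$$
Hypothesis (b) for $N_p$ and the inclusion $Q^{(j-v)}\subset Q^{(j'-v')}$ now give
$$\rho_{Q^{(j-v)}}(v)\le\rho_{Q^{(j-v)}}(v')+o(1)\le\rho_{Q^{(j'-v')}}(v')+o(1).$$
Taking expectations gives $\rho_Q(j)\le\rho_Q(j')+o(1)$.

*(ii) Both $s$ and $s'$ lie in a fixed compact subinterval of $(z+1,u+1)$.*

Let $Q^{[i]}=\partial^{-1}(x^iQ)\subset N_{p+1}$. These submodules decrease with $i$. Since $x$ is nilpotent on $Q$,
$$\dim Q_j=\sum_{i\ge0}\dim(x^iQ\cap\ker x)_{j+i}=\sum_{v>j-d}\dim\big(Q^{[v-j+d-1]}/I_{p+1}\big)_v.$$
By (8) for $p+1$, we may discard the terms $v>j_0$, and ignore $I_{p+1}$ in the others, at a cost of $o(\nu)$. Hence
$$\rho_Q(j)=\mathbb E\big[\rho_{Q^{[v-j+d-1]}}(v)\big]+o(1),\qquad v=\lceil dy\rceil,$$
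where now $y\in(s-1,u)$ has density proportional to $f$. The tail function of $y$ is $h(y+1)/h(s)$.

Couple $y$ and $y'$ by $h(y'+1)/h(s')=h(y+1)/h(s)$. As $h$ is strictly decreasing here, $y\le y'$. Log-concavity gives $h(y+1+s'-s)/h(y+1)\le h(s')/h(s)$, so $y'\le y+s'-s$.

Thus (9) holds again, and $Q^{[v-j+d-1]}\subset Q^{[v'-j'+d-1]}$. Hypothesis (b) for $N_{p+1}$ finishes this case as before.

*(iii) Both $s$ and $s'$ lie within a small $\epsilon$ of $z+1$.*

For every $v$, (4) gives
$$\dim Q_{v+1}\ge\dim Q_v-\dim(\ker x)_v\ge\dim Q_v-O(\nu/d).$$
Since $h$ is Lipschitz and $h(z+1)>0$, part (a) gives $\rho_Q(j)\le\rho_Q(j')+O(\epsilon)+o(1)$.

Any interval $[j,j']$ as in (b) splits into at most three intervals of these types. Add the inequalities and let $\epsilon\to0$. This proves (b) and completes the induction. ∎

## 5. Proof of Theorem 1

Let $V=H^0(L_d)$ and $R_j=H^0(B+jL_d)$. For $d\gg0$ we have $R_j=0$ for $j<0$, and $B+jL_d$ has no higher cohomology for $j\ge1$. Hence $k_{p,q}=0$ unless $0\le q\le n+1$ [EL, Cor. 3.3].

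**The alternating sum.** Since $\dim R_j$ is a polynomial in $j$ for $j\geq1$, we can write
$$\sum_j\dim R_j\,T^j=\frac{\sum_{i=0}^{n+1}h_iT^i}{(1-T)^{n+1}}.$$
For fixed $j\ge 0$ we have $\dim R_j/r\to j^n$. So $h_i/r\to\alpha_{n,i}$, where $\alpha_{n,0}=\alpha_{n,n+1}=0$. Taking Euler characteristics in the Koszul complex gives
$$\sum_q(-1)^qk_{p-q,q}=\sum_i(-1)^ih_i\binom{r-n}{p-i}.$$
Since $\binom{r-n}{p-i}/\binom rp\to t^i(1-t)^{n-i}$, it follows that
$$\frac1{r\binom rp}\sum_{q=0}^{n+1}(-1)^qk_{p-q,q}\longrightarrow-tE_n(t).\tag{10}$$

**Identifying the profile.** For $(\mathbf P^n,\mathcal O(d))$ with $B=0$, we have $k_{p,q}=\dim H^{(n)}_{p,qd}$ and $r\sim d^n/n!$. So Theorem 8 and (10) give
$$n!\sum_q(-\lambda)^qf_n(q)=-tE_n(t).\tag{11}$$
If $z_n$ is an integer, every term on the left vanishes, so $E_n(t)=0$. Otherwise the only nonzero term has $q=\lceil z_n\rceil\in\{1,\dots,n\}$, and
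$$0<n!f_n(q)=t^{1-q}(1-t)^q|E_n(t)|.$$

We have $f_n\le(1-t)^n$ and $|E_n(0)|=|E_n(1)|=1$. These facts force $\lceil z_n\rceil=1$ for $t$ near $0$, and $\lceil z_n\rceil=n$ for $t$ near $1$. By continuity, $z_n(t)$ takes each of the values $1,\dots,n-1$.

Since $E_n$ has at most $n-1$ zeros, each of these values is taken exactly once, and they are taken in increasing order. So $E_n$ has zeros $\tau_1<\dots<\tau_{n-1}$ in $(0,1)$, and $\lceil z_n\rceil=q$ on $(\tau_{q-1},\tau_q)$. We conclude that
$$n!\,f_n(q)=\beta_{n,q}(t)\quad\text{for all }q\in\mathbf Z.\tag{12}$$

**The upper bound for arbitrary $X$.** Choose $c$ such that $H=cA$ is very ample. Choose a finite surjection $\pi:X\to\mathbf P^n$ with $\pi^*\mathcal O(1)=\mathcal O(H)$, and let $D=H^n$ be its degree. The sheaf $\pi_*\mathcal O(B)$ has rank $D$, so it contains $\mathcal O(-a)^{\oplus D}$ for some fixed $a\ge1$.

Write $L_d=d'H+P'$, where $P'$ ranges over a finite set of divisors, each having a nonzero section $\sigma$. Put
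$$W=\sigma S_{d'}\subset V,\qquad R'_j=\sigma^j\,S_{jd'-a}^{\oplus D}\subset R_j\quad(j\ge0).$$
By asymptotic Riemann–Roch, $r\sim D(d')^n/n!$, and $\dim(R_j/R'_j)=O(d^{n-1})$ for each fixed $j$.

Choose a complement $W'$ to $W$, and let $\phi:V\to W\cong S_{d'}$ be the projection. Then $(d',V,\phi,p)$ is admissible. Moreover $R'$ is a submodule of the module $R^\circ$ of Lemma 4, and
$$K_{p,q}(R';V)\cong\big(H^{(n)}_{p,\,qd'-a}\big)^{\oplus D}.$$
Lemma 4 and the long exact sequence for $R'\subset R^\circ$ give
$$k_{p,q}\le D\dim H^{(n)}_{p,\,qd'-a}+\binom{r+1}p\dim(R_q/R_q').$$
By Theorem 8, the continuity of $f_n$, and (12),
$$\limsup\frac{k_{p,q}}{r\binom rp}\le\beta_{n,q}(t).$$

**Conclusion.** The upper bound proves the theorem whenever $\beta_{n,q}(t)=0$. For a given $t$, at most one index $q_0$ remains. Apply (10) with $p+q_0$ in place of $p$. All terms with $q\ne q_0$ tend to zero, so the remaining term converges. By (11) and (12), this gives $k_{p,q_0}/\big(r\binom rp\big)\to\beta_{n,q_0}(t)$. ∎

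## 6. Proof of Theorem 2

Let $L=L_d$, $V=H^0(L)$ and $M_L=\ker(V\otimes\mathcal O_X\to\mathcal O(L))$.

**The case $q\ge2$.** Here $K_{p,q}=H^{q-1}\big(\Lambda^{p+q-1}M_L\otimes\mathcal O(B+L)\big)$ by [EL, Cor. 3.3]. The proofs of Theorems 3.11 and 4.1 of [EL] produce a subscheme $Z\subset X$ and quotients $V\twoheadrightarrow U\twoheadrightarrow W$ with the following properties.

- The dimensions are $w=\dim W=O(d^{q-1})$ and $u=\dim U=r_d-O(d^{n-1})$.
- The natural maps $\sigma_U:\Lambda^uM_L\to\Lambda^uU\otimes\mathcal O_X\cong\mathcal O_X$ and $\sigma_W:\Lambda^wM_L\to\mathcal O_X$ both have image $\mathcal I_Z$.
- The map $H^{q-1}\big(\Lambda^uM_L\otimes\mathcal O(B+L)\big)\to H^{q-1}\big(\mathcal I_Z(B+L)\big)$ induced by $\sigma_U$ is nonzero.

Choose a basis $\xi_1,\dots,\xi_u$ of $U^*\subset V^*$ whose first $w$ members span $W^*$. Let $\iota_i$ be contraction by $\xi_i$ on $\Lambda^\bullet M_L$. Up to a nonzero scalar, $\sigma_U=\sigma_W\circ\iota_{w+1}\cdots\iota_u$. So some cohomology class $\gamma$ satisfies $\iota_{w+1}\cdots\iota_u\gamma\ne0$.

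The classes $\iota_I\gamma$, for subsets $I\subset\{w+1,\dots,u\}$ of a fixed size, are linearly independent. Indeed, contraction by the complement of $I$ kills all of them except $\iota_I\gamma$. This gives the bound with $a_d=w+1-q$ and $b_d=u+1-q$.

**The case $q=1$.** We follow [EL, Prop. 5.4]. Fix a sufficiently ample $H$, a section $0\ne s\in H^0(H)$, and $g\in H^0(B+H)\setminus sH^0(B)$. Put $V'=sH^0(L-H)$, and suppose $p\ge a_d:=h^0(B+H)$.

For $\omega\in\Lambda^{p+1}V'$, the element $\delta(\omega\otimes g)/s$ is a cycle in $\Lambda^pV\otimes H^0(B+L)$. If it equals $\delta\eta$, then $\omega\otimes g=s\eta$ by Lemma 6, and so $\omega=0$. With $b_d=\dim V'-1$, we obtain
$$k_{p,1}\ge\binom{b_d+1}{p+1}\ge\binom{b_d-a_d}{p-a_d}.$$

**The second range.** If $H^i(B)=0$ for $0<i<n$, then $K_{p,q}(X,B;L)$ is dual to $K_{r-n-p,\,n+1-q}(X,K_X-B;L)$ by [EL, Prop. 3.5]. Apply the first bound to the latter group. ∎

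## 7. Proof of Theorem 3

### Part (a)

The symmetry $\alpha_{n,i}=\alpha_{n,n+1-i}$ gives $\tau_i=1-\tau_{n-i}$. So for $q=(n+1)/2$ we have $\tau_{q-1}<\frac12<\tau_q$ and $\beta_{n,q}(\frac12)=\frac12|E_n(\frac12)|>0$. The formula follows from Theorem 1 and
$$\binom r{p_d}\sim2^r\sqrt{2/(\pi r)}\,e^{-a^2/2}.$$

For each fixed $q'$ we have the trivial bound $k_{p,q'}=O(r)\binom{r+1}p$. Together with Theorem 1 and the concentration of the binomial distribution, it gives
$$\sum_pk_{p,q'}=r2^r\big(\beta_{n,q'}(\tfrac12)+o(1)\big).$$
This proves the last assertion of (a).

### Part (b)

Let $S=\Bbbk[x_0,x_1,x_2]$, $T=\Bbbk[y_0,y_1,y_2]$, $R_j=S_{2jd}\otimes T_{jd}$ and $V=R_1$. Then $r\sim d^4$. Put
$$b=\dim T_d,\qquad U=\langle x_0^{2d},x_1^{2d},x_2^{2d}\rangle,\qquad W=U\otimes T_d,\qquad w=\dim W=3b\sim\tfrac32\sqrt r.$$
We first show that the weight one row is exponentially smaller than $\binom rp$ near $p=r/2$. We then show that this forces it to decrease faster than the conjectured Gaussian.

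**Lemma 9.** *For $d\gg0$ there is a $w$-dimensional subspace $\widetilde W\subset V$ with $K_{j,1}(R;\widetilde W)=0$ for all $j\ge b+2$.*

*Proof.* There are asymptotically $2d^2$ monomials in $S_{2d}\setminus U$, so we can choose $w$ distinct ones, $\mu_1,\dots,\mu_w$. Choose a basis $e_1,\dots,e_w$ of $W$ and an irreducible $g\in T_d$. Embed $W$ in $V$ by
$$e_i\mapsto e_i+\epsilon\,\mu_i\otimes g.$$
The Koszul map $\Lambda^jW\otimes V\to\Lambda^{j-1}W\otimes R_2$ becomes $\delta_0+\epsilon\delta_1$, where $\delta_1=\sum_i\iota_i\otimes\mu_ig$. Let $\hat\delta$ denote the Koszul differential on $\Lambda W\otimes\operatorname{Sym}W$.

Fix $j\ge b+2$. The kernel of $\delta_0+\epsilon\delta_1$ over $\Bbbk[\epsilon]$ is a direct summand of the source. We will show that every element $\omega_0+\epsilon\omega_1+\cdots$ of this kernel has $\omega_0\in\hat\delta(\Lambda^{j+1}W)$. It follows that for general $\epsilon\in\Bbbk$ the cycles have dimension at most $\binom w{j+1}$. This is the dimension of the boundaries, so a general $\epsilon$ gives the required $\widetilde W$.

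The ring $S$ is free over $\Bbbk[U]$ on the monomials with all exponents less than $2d$. Hence $\delta_0$ is block diagonal for the decomposition $V=W\oplus\bigoplus_\mu\mu\otimes T_d$, where $\mu$ runs over the monomials in $S_{2d}\setminus U$. Each $\mu$-block is the Koszul map
$$\theta:\Lambda^jW\otimes T_d\to\Lambda^{j-1}W\otimes U\otimes T_{2d}.$$
It is injective by Lemma 6, applied to $\mathcal O(1,d)$ and $\mathcal O(0,d)$ on $\mathbf P^2\times\mathbf P^2$. So $\delta_0\omega_0=0$ forces $\omega_0\in\Lambda^jW\otimes W$.

The $\mu_i$-component of $\delta_1\omega_0+\delta_0\omega_1=0$ now reads
$$g\,\iota_i\omega_0+\theta(\omega_{1,i})=0,\qquad\omega_{1,i}\in\Lambda^jW\otimes T_d.$$
Restrict this to $\mathbf P^2\times\{g=0\}$. Lemma 6, with $c=3$ and $\dim G=b-1$, shows that $\omega_{1,i}$ restricts to zero. So $\omega_{1,i}=\eta_i\otimes g$ for some $\eta_i\in\Lambda^jW$.

Cancelling $g$ gives $\iota_i\omega_0=-\hat\delta\eta_i$. Thus $\iota_i\hat\delta\omega_0=0$ for every $i$. Since $j\geq2$, this implies $\hat\delta\omega_0=0$. Exactness of the Koszul complex of $\operatorname{Sym}W$ gives $\omega_0\in\hat\delta(\Lambda^{j+1}W)$. ∎

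By Lemmas 4 and 9,
$$k_{p,1}\le(r+1)\sum_{j\le b+1}\binom wj\binom{r+1-w}{p-j}=(r+1)\binom{r+1}p\Pr\Big[\xi\le\frac w3+1\Big].$$
Here $\xi$ is the number of marked objects in a random $w$-subset of $r+1$ objects, of which $p$ are marked. Hoeffding's inequality for sampling without replacement [H] states that $\Pr[\xi\le\mathbb E\xi-\eta w]\le e^{-2\eta^2w}$. If $p/r\to\frac12$, the probability above is therefore at most $\exp\big(-(\frac1{12}-o(1))\sqrt r\big)$.

Put
$$\Pi(i)=k_{i+1,1}\Big/\binom{r+1}i,\qquad i_0=\lfloor r/2\rfloor,\qquad i_1=i_0+\lfloor\sqrt r\rfloor.$$
For large $d$ we have shown that
$$\Pi(i_0)\le e^{-\sqrt r/13}.\tag{13}$$

Write $R=\operatorname{Sym}V/\mathfrak a$. Since $\mathfrak a_1=0$,
$$K_{i+1,1}\cong\ker\big(\Lambda^iV\otimes\mathfrak a_2\to\Lambda^{i-1}V\otimes\mathfrak a_3\big).$$
The direct sum of these kernels is stable under contractions. By Lemma 5, $\Pi(i)=\sum_\gamma\pi_\gamma(i)$, where $\pi_\gamma(i)$ is the proportion of $i$-subsets that belong to a subset-closed family $\Delta_\gamma$.

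For any such family, $\pi_\gamma(i)^{1/i}$ is nonincreasing in $i\ge1$. This is the Bollobás–Thomason consequence of the Kruskal–Katona theorem [BT]. Using (13), we get
$$\Pi(i_1)\le\sum_\gamma\pi_\gamma(i_0)^{i_1/i_0}\le\Pi(i_0)\cdot\Pi(i_0)^{(i_1-i_0)/i_0}\le\big(e^{-2/13}+o(1)\big)\,\Pi(i_0).$$
Since $\binom{r+1}{i_1}/\binom{r+1}{i_0}\to e^{-2}$, and $k_{i_0+1,1}\neq0$ by Theorem 2,
$$\limsup_{d\to\infty}\frac{k_{i_1+1,1}}{k_{i_0+1,1}}\le e^{-2-2/13}.$$
The Conjecture, applied with $a=0$ and $a=2$, would make this ratio converge to $e^{-2}$. Hence it fails for this fourfold. ∎
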